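\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Sm}{\mathscr S_m}
\newcommand{\Hs}{\mathscr H}
\newcommand{\eps}{\varepsilon}

\title{Generic nondegeneracy of soap films}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On almost every smooth wire in $\R^3$, no soap film has a nontrivial Jacobi field. Triple lines and tetrahedral points are allowed. For such a wire the films are locally unique and move smoothly with the wire, and every solution of Plateau's problem is strictly stable.
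\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $W\subset\R^3$ be a \emph{wire}, that is, the closure of a bounded open set with smooth boundary, and call $\partial W$ the \emph{wall}. Plateau's laws prescribe five \emph{model cones}. Three are interior: a plane, the union $\mathbb Y$ of three half-planes meeting at $120^\circ$, and the cone $\mathbb T$ over the edges of a regular tetrahedron. The other two lie in a closed half-space: half of a plane and half of a $\mathbb Y$, both orthogonal to the boundary. A \emph{film} on $W$ is a compact set $K\subset\overline{\R^3\setminus W}$ with the following two properties.
\begin{itemize}
\item[(F1)] Every point has a neighbourhood in $K$ which is a bi-Lipschitz image of the unit ball of a model cone. The map is of class $C^{1,\alpha}$ on each closed flat piece, for some $\alpha>0$. The points sent to the wall are exactly those on the boundary of the half-space.
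\end{itemize}
This divides $K$ into finitely many open connected \emph{faces}, \emph{edges} (the triple lines), \emph{wall arcs}, and \emph{vertices} (the points modelled on $\mathbb T$ or on half of $\mathbb Y$).
\begin{itemize}
\item[(F2)] The faces are minimal, meet at $120^\circ$ along the edges, and are orthogonal to the wall.
\end{itemize}
We assume neither stability nor orientability, and we do not restrict the topology.

Let $\Hs$ be the space of normal fields $w$ of class $H^1$ on the faces whose three traces $w_1,w_2,w_3$ along each edge are the normal components of a single vector. The second variation of the area is the quadratic form
\begin{equation}\label{e:Q}
Q(w,w)=\int_{\rm faces}\big(|\nabla w|^2-|A|^2|w|^2\big)+\int_{\rm edges}\sum_{i=1}^3\kappa_i|w_i|^2+\int_{\rm wall\ arcs}\kappa|w|^2
\end{equation}
on $\Hs$. Here $\kappa_i$ and $\kappa$ are linear in the second fundamental forms of the faces and of the wall; see \cite{HMRR} for the edge term. A \emph{Jacobi field} is an element $w\in\Hs$ with $Q(w,\cdot)=0$. The film is \emph{degenerate} if it has a nonzero Jacobi field.

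Put $P:=C^\infty(\partial W)$. For $p\in P$ uniformly small, let $W_p$ be the wire bounded by the normal graph of $p$. A closed set $N\subset P$ is \emph{thin} if, for a nonempty open set of directions $e\in P$, every line parallel to $e$ meets $N$ in a set of length zero. A set is \emph{negligible} if countably many thin sets cover it. Negligible sets are meagre. By Fubini's theorem they are also null for the law of any convergent random series $\sum\xi_je_j$ in which the $\xi_j$ are independent and have densities and the $e_j$ span a dense subspace. We prove the following.

\begin{theorem}\label{t:main}
The set of those $p$ for which $W_p$ carries a degenerate film is negligible.
\end{theorem}

Following \cite{HP,DGM}, let $\mathcal C$ be a family of smooth embedded loops in $\R^3\setminus W$ which is closed under homotopy. \emph{Plateau's problem} asks for a relatively closed subset of $\R^3\setminus W$ of least area among those which meet every loop of $\mathcal C$. It has a solution whenever the infimum is finite \cite[Theorem 4]{DGM}.

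\begin{corollary}\label{c:main}
For every $p$ outside a negligible set the following holds.
\begin{itemize}
\item[(i)] There are at most countably many films on $W_p$. Each of them extends to a smooth family of films on the nearby wires. This family is locally unique among films with any given bound on the constants in {\rm(F1)}.
\item[(ii)] For every class $\mathcal C$, every solution of Plateau's problem on $W_p$ with finite area is a film, up to a null set. It is strictly stable: $Q(w,w)\geq c\|w\|_{H^1}^2$ on $\Hs$, for some $c>0$.
\end{itemize}
\end{corollary}

The method also applies to fixed boundaries. Let $\Gamma\subset\R^n$, $n\geq3$, be a smooth closed submanifold of codimension two. A \emph{film bounded by $\Gamma$} is defined as above, with the following models: a half-hyperplane with boundary $\Gamma$ at the points of $\Gamma$, and elsewhere a hyperplane, $\mathbb Y\times\R^{n-3}$ or, if $n=3$, the cone $\mathbb T$. Jacobi fields are now required to vanish on $\Gamma$.

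\begin{theorem}\label{t:fixed}
Among the small smooth normal perturbations of $\Gamma$, those which bound a degenerate film form a negligible set.
\end{theorem}

\subsection{Previous results on generic boundaries}
For smooth minimal submanifolds, nondegeneracy for a generic boundary is due to B\"ohme and Tromba \cite{BT} in the case of discs and to White \cite{W87} in general. Perturbations of the ambient metric are treated in \cite{W91}, in \cite{ACS} for free boundaries, and in \cite{ZW} for isolated conical singularities. Generic uniqueness of area-minimizing currents was established by Morgan \cite{Morgan} and extended to all codimensions in \cite{CMMS}. The results which perturb only the boundary rely on unique continuation from the boundary into the surface.

Caldini, Marchese and Steinbr\"uchel \cite{CMS} pointed out that this tool is no longer available when the singular set disconnects the regular part. For branched transport they overcame the difficulty by working in the flat topology, where new boundary points may be placed in the middle of the network. They proposed other problems with large singular sets as the next target. Soap films are the classical example, and a $C^\infty$-small perturbation of the wire does not touch their inner faces.

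The local structure of films is known by \cite{Taylor,KNS,Fang}, and rigidity theorems for them are proved in \cite{BM,GW}. We know of no earlier theorem on generic nondegeneracy for minimal surfaces with singular curves.

\subsection{Strategy of the proof}
On a smooth surface a nonzero Jacobi field has nonzero Cauchy data at the boundary, so a first order variation of the boundary detects it. This argument stops at an edge. On the cone $\mathbb Y$, let $\sigma$ be the coordinate along the edge and $x$ the distance from it. Then
\[
w_1=0,\qquad w_2=-w_3=\cosh x\cos\sigma
\]
solves the linearized equations. The edge slides inside the first sheet, and that sheet does not move. A Jacobi field could therefore be supported on a union $U$ of inner faces, where no first order variation of the wire sees it.

We use the nonlinearity instead. A wave of high frequency on the first sheet is partly reflected by the edge. At second order it pushes the edge in precisely the invisible direction, see Lemma \ref{l:wave}. Repeating this across successive edges, we obtain a substitute for unique continuation, Proposition \ref{p:transfer}. It concerns smooth relations which do not involve the film along a corridor starting at the wall. If such a relation survives all perturbations of the wire, then it also survives, to infinite order, all forces applied inside the corridor.

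In Section \ref{s:red} we show that a failure of Theorem \ref{t:main} would produce such a relation, for a corridor ending next to $U$. In Section \ref{s:proof} we violate the relation by pushing on an edge of $U$.

\begin{remark}
Several ideas are adapted from other settings. Oscillating solutions concentrated at a boundary are used by Kohn and Vogelius \cite{KV}, and by Henry \cite{Henry} in genericity problems. Higher order linearization is a standard device in inverse problems, see \cite{CLLO} for minimal surfaces. New control directions are generated by the nonlinearity in \cite{AS}. The selection of a maximal rank in Lemma \ref{l:relation} follows the Thom--Boardman stratification, and Section \ref{s:proof} uses the usual duality proof of Runge approximation.
\end{remark}

\begin{remark}
The proof needs a deformation theory at every singular point. We therefore claim nothing about area-minimizing currents mod $p$ in general, nor about films with singularities on a one-dimensional wire, whose possible cones are studied in \cite{DG}. For solid wires in $\R^3$ the regularity theory is complete, and Corollary \ref{c:main}(ii) needs no regularity assumption.
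\end{remark}

\section{Preliminaries}\label{s:prel}

A map between open subsets of Fr\'echet spaces is called \emph{smooth} if all its iterated directional derivatives exist and are jointly continuous. The implicit function theorem holds for such maps when the unknown lies in a Banach space \cite{Gl}.

For $m\geq1$ let $\Sm$ be the set of pairs $(p,K)$, with $K$ a film on $W_p$, which satisfy the following quantitative form of (F1). For every $x\in K$ there is a map as in (F1), with $\alpha=1/m$ and with bi-Lipschitz constant and $C^{1,\alpha}$ norms at most $m$, under which the ball of radius $1/2$ covers the $1/m$-neighbourhood of $x$ in $K$. We use the topology of $P$ for $p$ and the Hausdorff distance for $K$. Each $\Sm$ is second countable, and every film belongs to some $\Sm$. Put $\delta:=1/(4m)$.

By (F2), the tangent cone at a vertex is congruent to its model. Away from the vertices the faces are smooth up to the edges and the wall. This follows from the hodograph transform of \cite[\S5]{KNS} and Schauder estimates. Applying these estimates on annuli and interpolating with the $C^{1,\alpha}$ bound gives:
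\begin{itemize}
\item[(R)] On an annulus of radius $r$ around a vertex, rescaled to unit size, the film is at $C^j$ distance at most $C_jr^{2\delta}$ from its tangent cone. These bounds, and the $C^j$ bounds away from the vertices, are uniform along convergent sequences in $\Sm$.
\end{itemize}
Let $\varrho$ be a function which is smooth and positive off the vertices and equals, near each vertex, the distance from it. We write $C^{j,1/2}_\mu$ for the functions whose $C^{j,1/2}$ norm on each piece of size $\varrho$, rescaled to unit size, is $O(\varrho^\mu)$.

\subsection{The Jacobi operator}
Near an edge, $K$ consists of three \emph{sheets}. We use on each of them the arclength $\sigma$ of the edge and the distance $x$ from it. We orient the normals so that $N_1+N_2+N_3=0$ on the edge and regard the $w_i$ as scalars. The condition defining $\Hs$ is then $w_1+w_2+w_3=0$. Equivalently, $w_i=w_*\cdot N_i$ for a unique vector $w_*$ orthogonal to the edge. If $w_1=0$, then $w_*=\psi\,\partial_x$ is tangent to the first sheet, and we call $\psi$ the \emph{slide} of $w$.

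Integration by parts gives $Q(\phi,w)=\langle L\phi,w\rangle$, where $L\phi$ is the triple
\[
-\Delta\phi-|A|^2\phi\ \text{ on faces},\qquad \sum_i(\kappa_i\phi_i-\partial_x\phi_i)N_i\ \text{ on edges},\qquad \kappa\phi-\partial_x\phi\ \text{ on wall arcs}.
\]
The bracket integrates the three components against $w$, $w_*$ and $w$, respectively. The edge component vanishes exactly when $\kappa_i\phi_i-\partial_x\phi_i$ does not depend on $i$. By (R), $Q$ is a compact perturbation of the Dirichlet integral on $\Hs$. Smooth fields vanishing near the vertices are dense in $\Hs$, because points have zero capacity.

Off the vertices, $L$ is a formally self-adjoint elliptic boundary problem. We use two standard consequences of the local parametrix \cite[Chapter 20]{Ho}. First, $\phi$ is smooth wherever $L\phi$ is. Second, suppose that a continuous functional on smooth triples annihilates $L\phi$ for all smooth $\phi$ supported in an open set. Then on that set it has the form $\langle\cdot,w\rangle$, with $w$ smooth and $Lw=0$.

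Uniqueness for the Cauchy problem on a connected piece of a face gives the following facts for local solutions of $Lw=0$.
\begin{itemize}
\item[(U1)] If $w$ vanishes on an open subset of the piece, or on an interval of a wall arc bordering it, then $w$ vanishes on the whole piece.
\item[(U2)] If $w_1=0$ near an interval of an edge and the slide vanishes there, then $w_2=w_3=0$ near that interval.
\end{itemize}
Indeed, in the situation of (U2) all the $w_i$ vanish on the edge, so $\partial_xw_i=\partial_xw_1=0$ there.

\subsection{Charts}
Fix a \emph{centre} $(\bar p,K)\in\Sm$. In a chart we measure $p$ from $\bar p$.

Along each edge choose, in each sheet, a \emph{collar} whose width is a small multiple of $\varrho$, fibred over the edge by a smooth projection $\pi$. The collars meet only along their edges and miss the wall arcs. Let $\zeta$ be a cutoff supported in the collars and equal to $1$ near the edges. Both $\pi$ and $\zeta$ are taken with scale invariant bounds. A \emph{box} is the union of the three collars over an open interval compactly contained in an edge.

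Let $d$ be six times the number of interior vertices plus three times the number of vertices on the wall. Let $\X$ be the Banach space of pairs $u=(a,V)$ with $a\in\R^d$ and
\[
V=\zeta\,(V_1\circ\pi)+V_2 .
\]
Here $V_1$ is a vector field along the edges and orthogonal to them, $V_2$ is a normal field on the faces which vanishes on the edges, and both are of class $C^{2,1/2}_{1+\delta}$. For an open set $O\subset K$ away from the vertices, $\X(O)$ consists of the pairs $(0,V)$ with $V$ compactly supported in $O$.

Let $\Phi_p$ be the diffeomorphism which carries the wall at the centre to the perturbed wall by moving along the normal lines of $\partial W$, cut off in a thin shell. Put $\Psi_{p,a}:=\Phi_p\circ\Theta_{p,a}$. Here $\Theta_{p,a}$ preserves the wall, is supported in small balls around the vertices, and depends smoothly on $a$ and on the $1$-jets of $p$ at the wall vertices, with $\Theta_{0,0}={\rm id}$. We choose it so that $D\Psi_{p,a}$ is a rotation at each vertex, and so that $a$ is a system of coordinates for the resulting positions and rotations. It is obtained by cutting off affine maps in coordinates which flatten the wall. Finally, let $\exp$ be the exponential map of a metric for which the wall is totally geodesic. For small $z=(p,u)\in P\times\X$ set
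\[
X_z(x):=\Psi_{p,a}\big(\exp_xV(x)\big),\qquad K_z:=X_z(K).
\]

The first variation of the area of $X_z$ has three densities. They are minus the mean curvature vector on the faces, the sum of the outer conormals on the edges, and the projection of the conormal onto the wall on the wall arcs. Pull them back to $K$ and project them onto the normal spaces of the faces, of the edges and of the faces, respectively. This defines an element $F(z)$ of the space
\[
\Y:=C^{0,1/2}_{\delta-1}({\rm faces})\times C^{1,1/2}_\delta({\rm edges})\times C^{1,1/2}_\delta({\rm wall\ arcs}).
\]
For $v\in\X$, let $v^\perp$ be the normal part of the velocity $\dot X=D_uX_z\,v$. At a zero $z$ of $F$ we identify $\Y$ with the triples on $K_z$, so that $D_uF(z)v=Lv^\perp$.

\begin{lemma}\label{l:chart}
\begin{itemize}
\item[(i)] The map $F$ is smooth near $0$, and $F(z)=0$ if and only if $K_z$ is a film.
\item[(ii)] Every element of $\Sm$ close to the centre has the form $(p,K_z)$ for a zero $z=(p,u)$ of $F$. This zero is smooth off the vertices, depends continuously on the element, and is $0$ at the centre. We call these zeros \emph{admissible}.
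\item[(iii)] At an admissible zero close to $0$, the operator $D_uF(z)$ is Fredholm of index zero. The map $v\mapsto v^\perp$ identifies its kernel with the Jacobi fields of $K_z$. Its range is the annihilator of these Jacobi fields.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Near a vertex, the tangent planes of $X_z$ differ from those of a rotated model cone by an element of the Banach algebra $C^{1,1/2}_\delta$. The edge and wall components of $F$ are smooth functions of these planes and of the position, and they vanish for the rotated cone. The face component is linear in the second derivatives, which belong to $C^{0,1/2}_{\delta-1}$. Hence $F$ is smooth. The three densities are normal to the strata of $K_z$, so for small $z$ the projections lose no information.

(ii) Along a convergent sequence in $\Sm$, the maps in (F1) subconverge in $C^1$ on each piece. The five models are topologically distinct at their origins. Therefore vertices, edges, faces and tangent cones converge to the corresponding objects of the limit.

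Given $K'$ close to $K$, choose $a$ so that $\Psi_{p,a}^{-1}(K')$ has the same vertices and tangent cones as $K$. Its edges are graphs over those of $K$, and this determines $V_1$. Its faces are then graphs over the faces displaced by $\zeta(V_1\circ\pi)$, and this determines $V_2$. By (R), $V$ is bounded in $C^{3,1/2}_{1+2\delta}$ and depends continuously on $K'$ off the vertices. So it is continuous in $C^{2,1/2}_{1+\delta}$.

(iii) The index at $0$ is computed in Appendix \ref{a:index}, and it is locally constant. For $v\in\X$ the field $v^\perp$ is bounded and $|\nabla v^\perp|\leq C\varrho^{\delta-1}$. Hence $v^\perp\in\Hs$, and by density $Q(v^\perp,w)=\langle Lv^\perp,w\rangle$ for every $w\in\Hs$.

The map $v\mapsto v^\perp$ is injective. Indeed, if $v^\perp=0$, the terms of order $1$ and $\varrho$ at the vertices show that $a=0$, and then $V_1=0$ and $V_2=0$ by transversality. Thus the kernel injects into the Jacobi fields, and these inject into the annihilator of the range. Since the index is zero, both maps are onto.
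\end{proof}

We also need one formula for variations of the wire. Let $z$ be an admissible zero. Let $\dot p$ be supported near a point of a wall arc of $K_z$ and vanish along that arc. The corresponding velocity $\dot X$ vanishes on the arc. Therefore $D_pF(z)\dot p$ is the sum of $L\dot X^\perp$ and of a wall term due to the tilt of the wall. If $Lw=0$ on the part of the film moved by $\dot p$, we get
\begin{equation}\label{e:wall}
\langle D_pF(z)\dot p,w\rangle=\int_{\rm arc}\vartheta\,w\,\partial_N\dot p ,
\end{equation}
where $\vartheta$ is nowhere zero. The transversal derivative $\partial_N\dot p$ can be prescribed freely.

\subsection{Thick sets}
A nonempty space $Z$ with a continuous projection to $P$ is \emph{thick} if each of its nonempty open subsets has a projection which is not negligible. A subset of $\Sm$ whose projection is not negligible contains a thick subset: it suffices to remove the basic open sets on which the projection is negligible.

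\begin{lemma}\label{l:sard}
Let a thick space $Z$ be mapped continuously into $P\times\R^n$, compatibly with the projections to $P$. Let $f(p,t)$ be a smooth Banach valued map defined near its image.
\begin{itemize}
\item[(i)] If $f$ and $\partial_tf$ vanish on $Z$, so does $\partial_pf$.
\item[(ii)] If $f$ and all its derivatives in $t$ vanish on $Z$, so do all derivatives of $f$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $f$ is scalar. Suppose that $\partial_pf[e]\neq0$ at a point of $Z$. This persists on a closed neighbourhood of the point, with $t$ in a compact ball, and for all directions near $e$. Let $N$ be the projection to $P$ of the part of $\{f=0,\ \partial_tf=0\}$ in this neighbourhood. It is closed. Over a line in one of these directions, $\{f=0\}$ is a smooth hypersurface of $\R\times\R^n$, and $N$ consists of critical values of its projection to $\R$. By Sard's theorem $N$ is thin, which contradicts thickness. This proves (i).

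Under the hypothesis of (ii), apply (i) to every derivative of $f$ in $t$. It follows that $\partial_pf[e]$ satisfies the same hypothesis, and we iterate.
\end{proof}

\section{Generic absence of Jacobi fields: preliminary reductions}\label{s:red}

From here until the end of its proof, we assume that Theorem \ref{t:main} is false.

\subsection{Reduction to Jacobi fields which vanish near the wall}
Call a face \emph{active} if some Jacobi field is not identically zero on it. Negligible sets are closed under countable unions. Hence there are $m$ and a thick set $Z\subset\Sm$ on which the dimension $k\geq1$ of the space of Jacobi fields and the number of active faces are both constant. Fix a centre $(\bar p,K)\in Z$, and let $U$ be the union of the closed active faces of $K$.

In any chart with this centre, we shrink $Z$ to a small neighbourhood of the centre and regard it as a set of admissible zeros. The kernel of $D_uF$ has constant dimension on $Z$, so it varies continuously and active faces stay active. Their number is constant. Thus, at every point of $Z$, the active faces are exactly those of $U$.

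Let $w^1,\dots,w^k$ be a basis of the Jacobi fields of $K$. Choose smooth $y^1,\dots,y^k\in\Y$, compactly supported in the open active faces, with $\langle y^i,w^j\rangle=\delta_{ij}$. Put
\[
\beta y:=\sum_j\langle y,w^j\rangle\, y^j .
\]
This is a projection whose kernel is the range of $D_uF(0)$, and $\beta y$ depends only on the restriction of $y$ to $U$. For $z$ near $0$, the operator $(1-\beta)D_uF(z)$ is onto $\ker\beta$ and has a kernel of dimension $k$. Comparing dimensions,
\begin{equation}\label{e:ker}
\ker(1-\beta)D_uF(z)=\ker D_uF(z)\qquad\text{for }z\in Z.
\end{equation}

\begin{lemma}\label{l:nowall}
No active face borders a wall arc.
\end{lemma}

\begin{proof}
The solutions of $(1-\beta)F=0$ near $0$ form a smooth family $u(p,t)$, $t\in\R^k$. Let $f(p,t):=\beta F(p,u(p,t))$. On $Z$ we have $f=0$, and also $\partial_tf=0$ by \eqref{e:ker}. Lemma \ref{l:sard}(i) gives $\beta D_pF(0)=0$. By \eqref{e:wall} every Jacobi field vanishes on the wall arcs, and (U1) concludes the proof.
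\end{proof}

\subsection{Corridors and remote maps}
Every component of $K$ contains a wall arc. Otherwise it would be a compact stationary varifold in $\R^3$, which is impossible by dilation. Any two faces of a component are joined by a chain of faces in which consecutive ones share an edge.

Choose a shortest chain $f_0,\dots,f_\ell$ such that $f_0$ borders a wall arc and $f_\ell$ shares an edge with an active face. By minimality and Lemma \ref{l:nowall}, the faces of the chain are distinct and not active, and the edges between consecutive ones are not in $U$. Choose a simple arc in $K\setminus U$ which starts on a wall arc of $f_0$, crosses each of these $\ell$ edges once, and ends in $f_\ell$.

We now fix the chart. We take the collars, the balls around the vertices and the shell so thin that the arc has a neighbourhood $O$, the \emph{corridor}, of the following form.
\begin{itemize}
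\item $O$ is the union of connected open \emph{cells} $G_i\subset f_i$, an interval $\Lambda$ of a wall arc bordering $G_0$, and disjoint boxes $B_1,\dots,B_\ell$ around the crossing points. It meets the collars only in these boxes.
\item Two sheets of $B_i$ lie in $G_{i-1}$ and $G_i$, and the third meets no cell.
\item There is an open patch $\omega\subset\partial W$ around the starting point such that changing $p$ in $\omega$ changes $X_z$ and $F(z)$ only on a compact subset of $G_0\cup\Lambda$.
\end{itemize}
A smooth Banach valued map of $z$ is called \emph{remote} if its derivative vanishes in all directions of $C_c^\infty(\omega)\times\X(O)$. Derivatives and smooth functions of remote maps are remote. The map $\beta F$ is remote.

Choose cutoffs $\eta_0$ on $\partial W$ and $\eta$ on $K$, equal to $1$ on $\omega$ and on $O$, and put
\[
\Pi(p,a,V):=(\eta_0p,0,\eta V).
\]
Then $z\mapsto z-\Pi z$ is remote. Choose also a cutoff $\tilde\eta$ on $K$ equal to $1$ near the set where $F(z)$ and $F(z-\Pi z)$ can differ, and put $\tilde\eta(a,V):=(0,\tilde\eta V)$. We take $\eta$ and $\tilde\eta$ constant on the fibres of the collars. We take their supports disjoint from $U$, from the collars of the edges of $U$ and from the balls around the vertices. Since $F$ is a local operator,
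\begin{equation}\label{e:local}
\big(D_uF(z)-D_uF(z-\Pi z)\big)v=\big(D_uF(z)-D_uF(z-\Pi z)\big)\tilde\eta v\qquad\text{for }v\in\X.
\end{equation}
If $z\in Z$ and $v\in\ker D_uF(z)$, then $v^\perp$ vanishes outside $U$. By transversality, first $V_1$ and then $V_2$ vanish on the support of $\tilde\eta$. Thus
\begin{equation}\label{e:kerlocal}
\tilde\eta v=0\quad\text{and}\quad D_uF(z-\Pi z)v=0\qquad\text{for }z\in Z,\ v\in\ker D_uF(z).
\end{equation}

\subsection{Reduction to a remote relation}
We look for $k$ remote constraints which remove the kernel and still leave the equation $F=0$ solvable, to infinite order, for all nearby wires.

\begin{lemma}\label{l:relation}
There are a point $z_0=(p_0,u_0)\in Z$, as close to $0$ as we wish, and a remote map $c=\sum_jc_jy^j$ defined near $z_0$, with $c(z_0)=0$, which have the following properties. The map
\[
\tilde F:=(1-\beta)F+c
\]
has invertible derivative $D_u\tilde F(z_0)$. If $z(p,y)=(p,u(p,y))$ denotes the local solution of $\tilde F(z)=y$, then $p\mapsto\beta F(z(p,0))$ vanishes to infinite order at $p_0$.
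\end{lemma}

\begin{proof}
Fix a small neighbourhood of $0$. Consider all triples $(z_0,c,r)$ such that $z_0\in Z$ lies in this neighbourhood, $c$ is remote near $z_0$ with $c(z_0)=0$, the map $D_uc(z_0)$ is injective on $\ker D_uF(z_0)$, and $c_1,\dots,c_r$ vanish on $Z$ near $z_0$. Such triples exist with $r=0$: by \eqref{e:kerlocal}, we can use linear functionals of $z-\Pi z$. Choose a triple with $r\leq k$ maximal. By \eqref{e:ker}, $D_u\tilde F(z_0)$ is invertible. We work in a small neighbourhood of $z_0$.

For $j>r$ define $\xi_j(z)\in\X$ by
\[
(1-\beta)D_uF(z-\Pi z)\,\xi_j=0,\qquad D_uc(z)\,\xi_j=y^j .
\]
For $z\in Z$, the kernel of the first operator has dimension $k$ and contains $\ker D_uF(z)$ by \eqref{e:kerlocal}, so the two kernels coincide. Hence $\xi_j$ is well defined and remote near $z_0$. On $Z$ it belongs to $\ker D_uF$ and satisfies $\tilde\eta\xi_j=0$.

Let $\mathcal I$ be the class of Banach valued remote maps which vanish on $Z$. It contains $\beta F$ and the maps $\tilde\eta\xi_j$. We claim that
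\begin{equation}\label{e:closed}
h\in\mathcal I,\ j>r\quad\Longrightarrow\quad D_uh\,\xi_j\in\mathcal I .
\end{equation}
We may assume that $h$ is scalar. Suppose that $D_uh\,\xi_j\neq0$ at some $z_1\in Z$. Replace $c_j$ by $h$, subtract from the other components their values at $z_1$, and reorder. The new map still has injective derivative on $\ker D_uF(z_1)$, and $r+1$ of its components vanish on $Z$. This contradicts maximality and proves \eqref{e:closed}.

Write $z[p,t]:=z(p,\sum_{j>r}t_jy^j)$. Every point of $Z$ near $z_0$ has this form, with $t_j=c_j(z)$. By \eqref{e:local},
\[
D_u\tilde F(z)\,\xi_j=y^j+(1-\beta)\big(D_uF(z)-D_uF(z-\Pi z)\big)\tilde\eta\xi_j .
\]
Since $D_u\tilde F\,\partial_{t_j}u=y^j$, we obtain $\partial_{t_j}u=\xi_j+S\,\tilde\eta\xi_j$ for a smooth family $S$ of bounded operators. So, for $h\in\mathcal I$,
\[
\partial_{t_j}\big(h(z[p,t])\big)=D_uh\,\xi_j+(D_uh\,S)\,\tilde\eta\xi_j .
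\]
By \eqref{e:closed}, the right side is a finite sum of smooth operators applied to elements of $\mathcal I$. By induction the same is true of every derivative in $t$, so all of them vanish on $Z$. We conclude by applying Lemma \ref{l:sard}(ii) with $h=\beta F$.
\end{proof}

\section{Generic absence of Jacobi fields: perturbation argument}\label{s:pert}

\subsection{Waves which push an edge}
In the next lemma we compute modulo $s_1^2,\dots,s_n^2$. Statements about smoothness, supports and norms refer to the coefficients of the remaining monomials in $s$. The case $n=0$ is allowed.

\begin{lemma}\label{l:wave}
Let $z_0$ be an admissible zero close to $0$ and let $B$ be a box. Let $z(s)$, $s\in\R^n$, be a family with $z(0)=z_0$ which is smooth on $B$. Assume that on $B$ all components of $F(z(s))$ vanish, except possibly the face component on sheet $1$. Let $\chi(\sigma)$ be smooth and compactly supported in the edge of $B$. Then for large $\lambda$ there are smooth $v_\lambda(s)\in\X(B)$ such that
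\begin{equation}\label{e:wave}
D_uF(z(s))\,v_\lambda(s)=q_\lambda(s)+e_\lambda(s),\qquad \|v_\lambda\|+\|q_\lambda\|\leq C\lambda^2,\qquad\|e_\lambda\|\leq C\lambda^{-5},
\end{equation}
where $q_\lambda$ belongs to the closure in $\Y$ of $C_c^\infty(\text{\rm open sheet }1)$. Moreover, let $w$ be a smooth solution of $Lw=0$ on $B$ with $w_1=0$ and slide $\psi$. Then
\begin{equation}\label{e:push}
\lim_{\lambda\to\infty}\big\langle D_u^2F(z_0)\big(v_\lambda(0),v_\lambda(0)\big),w\big\rangle=-\frac32\int\psi\chi^2\,d\sigma .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: construction.} A variation supported in $B$ is determined by its normal components $\phi_1,\phi_2,\phi_3$ with respect to $X_{z(s)}$. These are subject only to $\sum\phi_i=0$ on the edge. Sheets $2$ and $3$ are minimal for every $s$, so on them $D_uF\,v$ is a multiple of their Jacobi operator applied to $\phi_i$. The edge is balanced for every $s$. Hence the edge component of $D_uF\,v$ is a linear combination of the differences of the three quantities
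\begin{equation}\label{e:three}
\partial_{n_i}\phi_i+\ell_i(\phi_2,\phi_3),\qquad i=1,2,3,
\end{equation}
where $n_i$ is the inner conormal and $\ell_i$ is linear of order zero.

Use the coordinates $(\sigma,x)$ of $K_{z_0}$ and put $t=\lambda x$. Let $\mathcal A$ be the class of products of $e^{-t}$ with a polynomial in $t$ whose coefficients are smooth functions of $\sigma$ supported in $\operatorname{supp}\chi$. For $i=2,3$ we seek
\[
\phi_i=\lambda^{-1}\operatorname{Re}\big(e^{\mathrm i\lambda\sigma}A_i(\sigma,\lambda x)\big),
\]
with $A_i$ a polynomial in $\lambda^{-1}$ and $s$ with coefficients in $\mathcal A$. Expand the coefficients of the operators in powers of $x=t/\lambda$. The two Jacobi equations, and the equality of the last two quantities in \eqref{e:three}, become
\[
(\partial_t^2-1)A_i=\dots,\qquad (\partial_tA_2-\partial_tA_3)|_{t=0}=\dots
\]
The omitted operators preserve $\mathcal A$ and carry a factor $\lambda^{-1}$ or $s_j$. In $\mathcal A$ we can always solve $(\partial_t^2-1)A=g$ with prescribed $\partial_tA|_{t=0}$. Starting from $A_2=A_3=\chi e^{-t}$, we therefore solve the equations recursively up to an error $O(\lambda^{-5})$ in $\Y$. Cutting off at a fixed small value of $x$ adds an exponentially small error.

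On sheet $1$ put $\phi_1:=(\gamma_0+\gamma_1x+\gamma_2x^2)\,\theta(\lambda x)$, where $\theta$ is a cutoff equal to $1$ near $0$. Choose $\gamma_0(\sigma)$ so that $\sum\phi_i=0$ on the edge. Choose $\gamma_1(\sigma)$ so that the first two quantities in \eqref{e:three} agree. Choose $\gamma_2(\sigma)$ so that the face component $q_\lambda$ of $D_uF\,v$ on sheet $1$ vanishes at $x=0$. Then $|\partial_\sigma^j\gamma_i|\leq C\lambda^{i+j-1}$. A smooth function vanishing on the edge is a $C^{0,1/2}$ limit of functions vanishing near it. This proves \eqref{e:wave}.

At $s=0$ we have $|\dot X|\leq C/\lambda$, $|\nabla\dot X|\leq C$, $\int|\nabla\phi_i|\leq C/\lambda$ and $\int|\nabla^2\phi_1|\leq C$. The function $\phi_1$ is supported in $\{x\leq C/\lambda\}$, and on the edge
\begin{equation}\label{e:trace}
\partial_\sigma\phi_1=2\chi\sin\lambda\sigma+O(\lambda^{-1}),\qquad\partial_x\phi_1=-\chi\cos\lambda\sigma+O(\lambda^{-1}).
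\end{equation}

\emph{Step 2: the limit.} Put $v=v_\lambda(0)$ and $X_\eps=X_{z_0+\eps v}$. Choose a continuous vector field $Y$ on $B$, smooth on each sheet and independent of $\lambda$, which has normal part $w$ and equals $w_*$ on the edge. On sheet $1$ it is tangent, and $Y=\psi\partial_x+O(x)$. Cut it off outside a neighbourhood of the supports of the $v_\lambda$. Let $g(\eps)$ be the first variation of the area of $X_\eps$ in the direction $Y$. We compute $g''(0)$ in two ways.

A displacement whose gradient has tangential block $M$ and normal row $b$ has Jacobian
\begin{equation}\label{e:jac}
\det(I+M)\sqrt{1+|b(I+M)^{-1}|^2}.
\end{equation}
Since $M$ is a $2\times2$ matrix, every cubic term contains two factors $b$. So the third variation of the area in the directions $(\dot X,\dot X,Y)$ is bounded by
\[
C\int|N\cdot\nabla\dot X|\leq C\int(|\nabla\phi|+|\dot X|)\leq C/\lambda .
\]
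The acceleration of $X_\eps$ is a smooth quadratic expression in $V$, so its gradient is also $O(\lambda^{-1})$. Hence $g''(0)=O(\lambda^{-1})$.

On the other hand, the first variation formula gives $g(\eps)=\langle F(z_0+\eps v),w_\eps\rangle$. Here the weights $w_\eps$ depend pointwise on $Y$ and on the $1$-jet of $X_\eps$, with $w_0=w$ and with $\dot w$ bounded independently of $\lambda$. Thus
\[
g''(0)=\langle D_u^2F(z_0)(v,v),w\rangle+2\langle q_\lambda,\dot w\rangle+O(\lambda^{-5}).
\]
On sheet $1$, $w_\eps$ is a smooth multiple of $N_\eps\cdot Y$, which vanishes at $\eps=0$. Therefore
\[
\dot w=\dot N\cdot Y=-\partial_Y\phi_1+O(\lambda^{-1}),\qquad q_\lambda=-\Delta\phi_1-|A|^2\phi_1 .
\]
Using the bounds of Step 1 and integrating by parts in $\{x>0\}$, we find
\begin{align*}
2\langle q_\lambda,\dot w\rangle&=2\iint\psi\,(\partial_x^2\phi_1+\partial_\sigma^2\phi_1)\,\partial_x\phi_1\,dx\,d\sigma+O(\lambda^{-1})\\
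&=\int_{x=0}\psi\,\big((\partial_\sigma\phi_1)^2-(\partial_x\phi_1)^2\big)\,d\sigma+O(\lambda^{-1}).
\end{align*}
By \eqref{e:trace} this tends to $(2-\frac12)\int\psi\chi^2$, and \eqref{e:push} follows.
\end{proof}

\subsection{Propagation of remote relations along the corridor}

\begin{proposition}\label{p:transfer}
Let $z_0=(p_0,u_0)$ be an admissible zero close to $0$. Let $\tilde F=F+R$, where $R$ is remote, $R(z_0)=0$, and the values of $R$ vanish on $O$. Assume that $D_u\tilde F(z_0)$ is invertible, and let $z(p,y)$ be the local solution of $\tilde F=y$. Let $h$ be remote, and put $H(p,y):=h(z(p,y))$.

If $H$ vanishes to infinite order at $(p_0,0)$ along $C_c^\infty(\omega)\times\{0\}$, then it vanishes to infinite order there along $C_c^\infty(\omega)\times C_c^\infty(G_0\cup\dots\cup G_\ell)$.
\end{proposition}

\begin{proof}
We may assume that $h$ is scalar. Differentiate the identity $H(p,\tilde F(p,u))=h(p,u)$ and use that $h$ and $R$ are remote. For $v\in\X(O)$ and $\dot p\in C_c^\infty(\omega)$ we obtain, at all points near $z_0$,
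\begin{gather}
\partial_yH[D_uF\,v]=0,\label{e:id1}\\
\partial_pH[\dot p]+\partial_yH[D_pF\,\dot p]=0,\label{e:id2}\\
\partial_y^2H[D_uF\,v,D_uF\,v]+\partial_yH[D_u^2F(v,v)]=0.\label{e:id3}
\end{gather}

For a finite list $I$ of smooth directions in $P\times\Y$, let $\partial_I$ be the corresponding derivative at $(p_0,0)$, and put
\[
w_I:=\partial_I\partial_yH\in\Y^* .
\]
Each $\partial_Iu$ is smooth on $O$. This follows by induction from elliptic regularity, because on $O$ the triple $L(\partial_Iu)^\perp$ is a smooth expression in derivatives of lower order. We say that a functional vanishes on an open set if it annihilates the smooth triples compactly supported in that set.

Call a space $\mathcal E$ of directions \emph{null} if $\partial_IH=0$ for every list $I$ in $\mathcal E$, including the empty list. By assumption $C_c^\infty(\omega)\times\{0\}$ is null. Choose discs $D_i\subset G_i$ disjoint from the boxes. We add to this space, in turn,
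\[
C_c^\infty(D_0),\ C_c^\infty(G_0),\ C_c^\infty(D_1),\ C_c^\infty(G_1),\ \dots,\ C_c^\infty(G_\ell),
\]
and we show that it stays null. Let $\mathcal E$ be the space already known to be null and let $\mathcal N$ be the next summand. Put
\[
\Omega:=\begin{cases}G_i&\text{if }\mathcal N=C_c^\infty(G_i),\\ G_0\cup\Lambda&\text{if }\mathcal N=C_c^\infty(D_0),\\ G_i\cup B_i&\text{if }\mathc N=C_c^\infty(D_i),\ i\geq1.\end{cases}
\]
We prove by induction on $r$ the statement
\begin{itemize}
\item[$(*_r)$] $\partial_IH=0$ for every list $I$ in $\mathcal E\cup\mathcal N$ with at most $r$ entries outside $\mathcal E$.
\end{itemize}
It holds for $r=0$. Assume $(*_r)$. To obtain $(*_{r+1})$ it suffices to show that $w_I$ vanishes on $\Omega$ for each list $I$ as in $(*_r)$. By a second induction, on the length of $I$, we may assume that $w_J$ vanishes on $\Omega$ for every proper sublist $J$.

Apply $\partial_I$ to \eqref{e:id1}, with $v$ smooth and supported in $\Omega$. All terms containing some $w_J$ vanish, and there remains $w_I[Lv^\perp]=0$. So on $\Omega$ the functional $w_I$ is given by a smooth solution of $Lw_I=0$. We distinguish the three cases.

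\emph{Case 1: $\mathcal N=C_c^\infty(G_i)$.} Since $C_c^\infty(D_i)\subset\mathcal E$, the statement $(*_r)$ gives $w_I=0$ on $D_i$. By (U1), $w_I=0$ on $G_i$.

\emph{Case 2: $\mathcal N=C_c^\infty(D_0)$.} Apply $\partial_I$ to \eqref{e:id2}. The first term vanishes by $(*_r)$, and there remains $w_I[D_pF(z_0)\dot p]=0$. By \eqref{e:wall}, $w_I$ vanishes on an interval of $\Lambda$. By (U1), it vanishes on $\Omega$.

\emph{Case 3: $\mathcal N=C_c^\infty(D_i)$ with $i\geq1$.} Let sheet $1$ of $B_i$ be the one contained in $G_{i-1}$. Since $C_c^\infty(G_{i-1})\subset\mathcal E$, the statement $(*_r)$ gives $w_I=0$ on this sheet. Let $\psi$ be the slide of $w_I$.

Write $I=(e_1,\dots,e_n)$ and let $z(s)$ be the solution corresponding to $(p_0,0)+\sum s_je_j$. On $B_i$ we have $F=\tilde F$, and the directions $e_j$ can be nonzero there only on sheet $1$. So Lemma \ref{l:wave} applies. Insert $v_\lambda(s)$ in \eqref{e:id3} and take the coefficient of $s_1\cdots s_n$.

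The first term of \eqref{e:id3} gives finitely many expressions $\partial_J\partial_y^2H[\cdot,\cdot]$, with $J$ a sublist of $I$, evaluated on coefficients of $q_\lambda+e_\lambda$. Those in which both entries come from $q_\lambda$ vanish by $(*_r)$, since these entries lie in the closure of $\mathcal E$. The others are $O(\lambda^{-3})$. In the second term only $w_I[D_u^2F(z_0)(v_\lambda(0),v_\lambda(0))]$ survives.

Letting $\lambda\to\infty$ and using \eqref{e:push}, we get $\int\psi\chi^2=0$ for every $\chi$. So $\psi=0$. By (U2) and (U1), $w_I$ vanishes on $\Omega$.
\end{proof}

\section{Proof of Theorem \ref{t:main} and of its consequences}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $z_0$, $c$ and $\tilde F$ be given by Lemma \ref{l:relation}, and write $f:=f_\ell$. Recall that $f$ shares an edge with an active face and that every Jacobi field of $K_{z_0}$ vanishes on $f$. Choose a Jacobi field $w$ which is not identically zero on that active face. Near the common edge, let sheet $1$ lie in $f$. By (U2) and (U1) the slide $\psi$ of $w$ is not identically zero. Replacing $w$ by $-w$ if necessary, we have $\psi>0$ on an interval. Define
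\[
\mathcal B(v,v'):=\langle D_u^2F(z_0)(v,v'),w\rangle .
\]

\emph{Step 1: $\mathcal B$ vanishes on the responses to forces in $G_\ell$.} The map $R=c-\beta F$ is remote, and its values vanish on $O$. So Proposition \ref{p:transfer} applies with $h=\beta F$. For $q\in C_c^\infty(G_\ell)$ it gives
\[
\beta F(z(p_0,\eps q))=O(\eps^3).
\]
Since $\beta q=0$, the equation $\tilde F=\eps q$ implies $(1-\beta)F=\eps q$. Hence $F(z(p_0,\eps q))=\eps q+O(\eps^3)$.

Let $v_q:=D_u\tilde F(z_0)^{-1}q$. Differentiating once in $\eps$ gives $D_uF(z_0)v_q=q$. Differentiating twice shows that $D_u^2F(z_0)(v_q,v_q)$ lies in the range of $D_uF(z_0)$. By Lemma \ref{l:chart}(iii), $\mathcal B(v_q,v_q)=0$.

\emph{Step 2: extension to forces in all of $f$.} Let $\X_f$ be the space of smooth variations with $a=0$, $V_1=0$ and $V_2$ compactly supported in $f$. Since $w=0$ on $f$, we have $\mathcal B(v,\cdot)=0$ for $v\in\X_f$. Therefore $\mathcal B$ vanishes on the closed subspace
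\[
\mathcal V:=\overline{\{v_q:q\in C_c^\infty(G_\ell)\}+\X_f}.
\]
We claim that
\begin{equation}\label{e:runge}
D_uF(z_0)v\in\overline{C_c^\infty(f)}\quad\Longrightarrow\quad v\in\mathcal V+\ker D_uF(z_0).
\end{equation}
The space on the right is closed, so we can use the Hahn--Banach theorem. A functional which annihilates this space has the form $w'\circ D_uF(z_0)$ with $w'\in\Y^*$, because the range of $D_uF(z_0)$ is closed. Testing with $\X_f$ shows that $w'$ solves the Jacobi equation in $f$. Testing with the $v_q$ shows that $w'=0$ on $G_\ell$. By (U1), $w'$ annihilates $C_c^\infty(f)$ and hence its closure. This proves \eqref{e:runge}.

Since the kernel has dimension $k$, every $(k+1)$-dimensional space of variations as on the left of \eqref{e:runge} contains some $v\neq0$ with $\mathcal B(v,v)=0$.

\emph{Step 3: contradiction.} Choose $k+1$ disjoint boxes over the interval where $\psi>0$. In each of them apply Lemma \ref{l:wave} with $n=0$ and $\chi\neq0$. We obtain $v^j_\lambda$, $q^j_\lambda$ and $e^j_\lambda$ for $j=0,\dots,k$.

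All Jacobi fields vanish on $f$, so $q^j_\lambda$ lies in the range of $D_uF(z_0)$, and therefore so does $e^j_\lambda$. Correcting $v^j_\lambda$ by a term of norm $O(\lambda^{-5})$, we get $\hat v^j_\lambda$ with
\[
D_uF(z_0)\hat v^j_\lambda=q^j_\lambda\in\overline{C_c^\infty(f)} .
\]
The boxes are disjoint and $\|v^j_\lambda\|\leq C\lambda^2$. So by \eqref{e:push} the matrix $\mathcal B(\hat v^i_\lambda,\hat v^j_\lambda)$ converges to a diagonal matrix with negative diagonal entries. For large $\lambda$ it is negative definite, which contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Let $p$ lie outside the set of Theorem \ref{t:main}.

(i) By Lemma \ref{l:chart}(iii), $D_uF(0)$ is invertible in a chart centred at any film on $W_p$. The implicit function theorem gives the smooth family, and Lemma \ref{l:chart}(ii) gives its local uniqueness in each $\Sm$. In particular, the films on $W_p$ which belong to $\Sm$ form a discrete subset of a second countable space. So they are countably many.

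(ii) By Appendix \ref{a:reg}, we may assume that the solution is a film. Let $w\in\Hs$ be smooth and vanish near the vertices. It is the normal part of a field $V$ as in Section \ref{s:prel}, and $V$ extends to a compactly supported Lipschitz field tangent to the wall. For small $\eps$, the maps $\exp(\eps V)$ are homeomorphisms of the complement of the wire, isotopic to the identity. So they preserve the spanning condition, and $Q(w,w)\geq0$. By density $Q\geq0$ on $\Hs$. A nonnegative compact perturbation of the Dirichlet integral with trivial kernel is coercive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fixed}]
The proof of Theorem \ref{t:main} applies with the following changes.

Now $P$ is the space of smooth normal fields along $\Gamma$, and $\Phi_p$ moves a thin tube around $\Gamma$. We take $\exp_xV=x+V$, we require $V_2=0$ on $\Gamma$, and we drop the wall components of $F$ and $\Y$. The operator $L$ carries the Dirichlet condition on $\Gamma$. We have $D_pF\,\dot p=L\dot X^\perp$, where $\dot X^\perp$ has arbitrary boundary values $\dot p\cdot N$. By Green's formula, \eqref{e:wall} is replaced by
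\[
\langle D_pF\,\dot p,w\rangle=\pm\int_\Gamma(\dot p\cdot N)\,\partial_xw .
\]
In Lemma \ref{l:nowall} and in Case 2 of Proposition \ref{p:transfer}, this again shows that the Cauchy data of $w$ vanish. For $n=3$ nothing else changes.

For $n\geq4$ there are no vertices, and we use ordinary H\"older spaces. A box lies over a small ball of the edge. In Lemma \ref{l:wave} we take for $\sigma$ a local function on the edge with unit gradient, and we let the amplitudes depend on all the variables of the edge. The additional terms in Step 1 carry a factor $\lambda^{-1}$. In Step 2, the determinant in \eqref{e:jac} now has a cubic part. Its contribution is linear in the $2\times2$ minors of $\nabla\dot X$. Since $V_1$ oscillates only in $\sigma$, the matrix $\nabla\dot X$ has rank one up to $O(|\nabla\phi|+\lambda^{-1})$. So this contribution is also $O(\lambda^{-1})$, and \eqref{e:push} holds as before.
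\end{proof}

\appendix
\section{The index of the Jacobi operator}\label{a:index}

Near a vertex, pass to logarithmic polar coordinates and cut each sector along its bisector. Then $L$ becomes an elliptic boundary system on a half-strip. By (R), its coefficients converge exponentially to those of the model cone.

Let $\Lambda_0$ be the nonnegative operator $-d^2/d\theta^2$ on the links of the model cones of all the vertices. At the triple points of a link it carries the conditions $\sum\phi_i=0$ and $\phi_1'=\phi_2'=\phi_3'$, and at the wall it carries the Neumann condition. We use the following standard facts on conical points \cite{MP,NP}.
\begin{itemize}
\item On the fields of class $C^{2,1/2}_\mu$ with $\sum\phi_i=0$ along the edges, $L$ is Fredholm if $\mu^2$ is not an eigenvalue of $\Lambda_0$.
\item When $\mu$ increases through a value for which $\mu^2$ is an eigenvalue, the index drops by its multiplicity. At $\mu=0$ it drops by twice the multiplicity.
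\item By formal self-adjointness, the indices for the weights $\mu$ and $-\mu$ are opposite.
\end{itemize}
So the index for the weight $1+\delta$ is minus the number of eigenvalues in $[0,(1+\delta)^2)$, provided $(1+\delta)^2$ is not an eigenvalue. We now count these eigenvalues.

\emph{The cone $\mathbb T$.} The link consists of six arcs of length $\theta_0=\arccos(-1/3)$. They join unit vectors $e_1,\dots,e_4$, and we denote their normals by $N_{ij}$. Let $0\leq\mu<\pi/\theta_0$. An eigenfunction with eigenvalue $\mu^2$ is determined by the vectors $V_i\perp e_i$ which give its values at the triple points. Since $\sum_{j\neq i}N_{ij}\otimes N_{ij}=\frac32I$ on $e_i^\perp$, the condition on the derivatives reads
\[
MV=\tfrac32\cos(\mu\theta_0)\,V,\qquad (MV)_i:=\sum_{j\neq i}(V_j\cdot N_{ij})N_{ij}.
\]
The operator $M$ is symmetric on a space of dimension $8$. It has trace zero and norm at most $3/2$. Translations give its eigenvalue $3/2$ three times, and rotations give $-1/2$ three times. The remaining two eigenvalues sum to $-3$, so both equal $-3/2$. Hence the only roots below $\pi/\theta_0>5/4$ are $\mu=0$ and $\mu=1$, each of multiplicity three.

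\emph{Half of $\mathbb Y$.} The link consists of three arcs of length $\pi/2$, and $\phi_i=c_i\cos\mu(\frac\pi2-\theta)$. The conditions say that $\cos(\mu\pi/2)\sum c_i=0$ and that $\mu\sin(\mu\pi/2)\,c_i$ is independent of $i$. The roots below $2$ are $\mu=0$, of multiplicity two, and $\mu=1$, of multiplicity one.

Since $0<\delta\leq1/4$, the index of $L$ for the weight $1+\delta$ is $-d$. This operator is the restriction of $D_uF(0)$ to $\{a=0\}$, a subspace of codimension $d$. So $D_uF(0)$ has index zero.

\section{Solutions of Plateau's problem are films}\label{a:reg}

Let $K$ be a solution on $W$ with finite area. We may replace it by the support of its area measure. Indeed, if a loop of $\mathcal C$ missed this support, almost all nearby parallel loops would miss $K$.

We claim that $E:=K\cup\partial W$ is \emph{sliding minimal}. This means that its area is not decreased by any Lipschitz map $\varphi:E\to\overline{\R^3\setminus W}$ which is the endpoint of a deformation in a small ball keeping $\partial W$ in $\partial W$.

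Extend $\varphi$ continuously to $\R^3$, so that it is the identity outside the ball, maps the closed ball into itself, and maps $W$ into $W$. Consider a slightly larger closed ball $D$. If $K\cup W$ separates two points of $\partial D$ in $D$, then so does its image under $\varphi$. This is the degree argument in Step three of the proof of \cite[Theorem 4]{DGM}.

Suppose that a loop of $\mathcal C$ missed $\varphi(E)$. We could then replace its arcs in $D$ by arcs in $D\setminus(K\cup W)$ with the same endpoints. Since $D\setminus W$ is simply connected, the new loop would belong to $\mathcal C$ and miss $K$, which is impossible. So $\varphi(E)\setminus W$ is a competitor for $K$. Moreover $\varphi(\partial W)=\partial W$, again by degree. The claim follows.

In particular $K$ is Almgren minimal off $W$. It is bounded, because it has finite area and satisfies the lower density bound. By Taylor's theorem \cite{Taylor}, near each interior point $K$ is $C^{1,\alpha}$-diffeomorphic to a plane, to $\mathbb Y$ or to $\mathbb T$.

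At the wall we use Fang's theorem \cite[Theorem 1.2]{Fang}. It applies to sliding minimal sets which lie in a smooth closed domain of $\R^3$ and contain its boundary. Near each boundary point, such a set is the image under a $C^{1,\alpha}$ diffeomorphism of one of three cones in the half-space: the boundary plane, or its union with an orthogonal half-plane, or its union with an orthogonal half of $\mathbb Y$. Hence $\overline K$ satisfies (F1), and the vanishing of the first variation gives (F2).

\end{document}
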